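# THE GENUS OF CURVES IN VERY GENERAL ABELIAN VARIETIES

Claude

*Autonomous unpublished manuscript*

**Résumé** – Toute courbe tracée sur une variété abélienne complexe très générale de dimension $n$ est de genre géométrique au moins $2^{\,n-O(\sqrt n\log n)}$.

**Abstract** – We prove that every curve on a very general complex abelian variety of dimension $n$ has geometric genus at least $2^{\,n-O(\sqrt n\log n)}$. The proof degenerates the abelian variety one dimension at a time and follows a set of points on the curve whose size nearly doubles at each step.

## 1. Introduction

Every abelian variety is a quotient of a Jacobian, and it is an old problem to decide how large this Jacobian has to be. Equivalently, one asks for the least geometric genus of a curve on a very general principally polarized abelian variety of dimension $n$.

An intersection of $n-1$ general translates of the theta divisor has genus $1+(n-1)\,n!/2$. In the other direction, Alzati and Pirola ([AP]) found a quadratic lower bound, which Pirola ([P2]) improved to $1+n(n-1)/2$ for $n\ge4$. Small dimensions are studied in [BCV]. Engel and Schreieder ([ES]), building on [EGS], recently showed that the *degree* of a curve grows at least like $e^{n/2+o(n)}$. This gives no bound on the genus, since multiplication by an integer increases the degree and does not increase the genus. Alvarado ([A], example 4.7) points out that his approach to degrees would require an exponential improvement of Pirola's theorem.

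We obtain such an improvement (theorem 6.1): *every curve on a very general polarized complex abelian variety of dimension $n\ge2$ has geometric genus at least*
$$1+2^n\,(4n)^{-8\sqrt n}.$$
In particular, for each $\rho<2$, the minimal genus exceeds $\rho^n$ for all large $n$. We do not determine its exact order of growth, and the gap with the factorial upper bound remains.

Here is the idea. Let an abelian variety degenerate to an extension by $\mathbf C^*$ of an abelian variety $B$, and let some points of a curve go to infinity at different speeds. By the maximum principle, each of these points gives two points on the limit curve in $B$, with at most one exception for each component of that curve (§§3 and 4). For the exceptions to be negligible, we need many points to start with. We cannot ask the curve to pass through many general points, but it is enough to prescribe their speeds during a limited number of degenerations. We show in §5 that if the curves of a family join two general points, this can be done for about $\sqrt n$ points and $\sqrt n$ degenerations.

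Induction on the dimension by specialization goes back, in this subject, to Pirola ([P1]), and was developed by Voisin ([V]). Dual graphs of curves in degenerating abelian varieties are central in [EGS]. The harmonicity in lemma 3.4 is the balancing condition of tropical geometry, and placing point conditions at distinct heights is familiar from floor diagrams ([BM]). Lemma 4.1 uses the cup-product argument of Lusternik and Schnirelmann.

## 2. Generic abelian varieties and free subvarieties

Ground fields are algebraically closed of characteristic $0$. A *curve over* an abelian variety $A$ is a smooth projective curve $C$, possibly disconnected, with a finite morphism $f:C\to A$. It *passes through* the points of $f(C)$. Its *weight* is
$$-\chi(\mathcal O_C)=\sum_i\bigl(g(C_i)-1\bigr),$$
where the $C_i$ are its connected components.

**(2.1)** Consider pairs $(A,b)$, where $A$ is a principally polarized abelian variety of dimension $m$ and $b=(b_1,\dots,b_s)\in A^s$, with $s\ge0$. We call such a pair *generic* if it lies over the generic point of the corresponding moduli space over $\mathbf Q$. A very general complex pair is generic, and any two generic pairs become isomorphic over a common extension field. If $(A,b)$ is generic, then $A$ is simple and $b_1,\dots,b_s$ are linearly independent over $\mathbf Z$. For $\lambda\in\mathbf Z^s$, we write $b_\lambda=\sum\lambda_jb_j$.

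For $m\ge2$, let $\gamma(m)$ be the least weight of a connected curve over a generic $A$ of dimension $m$. By spreading out and specializing, it does not depend on the ground field. One has $\gamma(m)\ge1$ and $\gamma(2)=1$. We set
$$\varphi(m)=2^m/\gamma(m).$$

**(2.2)** Fix integers $r\ge1$ and $0\le w\le\dim A$. If $\xi=(\xi_1,\dots,\xi_w)$ is a sequence of $1$-forms, or of cohomology classes of degree $1$, on $A$, we set
$$[\xi]=\bigwedge_{i=1}^r pr_i^*(\xi_1\wedge\dots\wedge\xi_w),$$
a form or a class of degree $rw$ on $A^r$. An irreducible subvariety $Z$ of $A^r$ is *$w$-free* if there are regular $1$-forms $\xi_1,\dots,\xi_w$ on $A$ such that $[\xi]$ restricts to a non-zero form on the smooth locus of $Z$. Every irreducible subvariety is $0$-free. The condition on $\xi$ is open, so the notion is insensitive to extensions of the ground field.

A complex principally polarized abelian variety $A$ is *Hodge generic* if its Hodge group is the full symplectic group. This holds outside a countable union of proper closed analytic subsets of the Siegel space ([BL], chapter 17). An *isotropic $w$-frame* is a basis of a $w$-dimensional isotropic subspace of $H^1(A,\mathbf C)$.

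**Lemma 2.3.** – *Let $A$ be Hodge generic, let $Y$ be a closed algebraic subset of $A^r$, and let $\xi$ be an isotropic $w$-frame. Then $[\xi]$ restricts to a non-zero class on $Y$ if and only if some irreducible component of $Y$ is $w$-free.*

**Proof.** Let $\widetilde Y$ be the disjoint union of desingularizations of the components of $Y$. The maps from $H^{rw}(A^r,\mathbf Q)$ to $H^{rw}(Y,\mathbf Q)$ and to $H^{rw}(\widetilde Y,\mathbf Q)$ have the same kernel ([D], proposition 8.2.7). This kernel is a sub-Hodge structure, so its complexification is stable under the diagonal action of $Sp(H^1(A,\mathbf C))$. By Witt's theorem, this group acts transitively on isotropic $w$-frames. The vanishing of $[\xi]$ on $Y$ is therefore independent of $\xi$.

We may thus take for $\xi$ any $w$ independent holomorphic forms. The lemma follows, since a non-zero holomorphic form on $\widetilde Y$ has a non-zero cohomology class. ∎

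**(2.4)** Let $F$ be a finite subset of $\{1,\dots,r\}\times\mathbf Z^s$ and let $\delta$ be a positive integer. We say that $(F,\delta)$ is *$w$-realizable in dimension $m$* if, for a generic pair $(A,b)$ of dimension $m$, there exist:

- a family $f:\mathcal C\to A$ of curves over $A$ of weight at most $\delta$, parametrized by an irreducible variety $T$;
- a morphism $(a_1,\dots,a_r):T\to A^r$ whose image has $w$-free closure;
- for each $(i,\lambda)\in F$, a section of $\mathcal C\to T$ whose composition with $f$ is $a_i+b_\lambda$.

As in (2.1), this does not depend on the ground field $k$ of the generic pair. By spreading out, it suffices to find, over some extension of $k$, one curve of weight at most $\delta$ through the points $a_i+b_\lambda$, where the smallest $k$-subvariety of $A^r$ containing $a$ is $w$-free.

When $r=1$, we may replace $T$ by $T\times A$ and translate the curves, so that $a_1$ becomes surjective. In this case the notion does not depend on $w\le m$, and we simply say *realizable*.

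## 3. Curves in a degenerating abelian variety

In this section, we fix integers $m\ge2$, $s\ge0$, $N\ge1$ and $u_1,\dots,u_s$.

**(3.1)** Let
$$\Omega=\begin{pmatrix}\tau&\beta\\{}^t\beta&\sigma\end{pmatrix}$$
be a period matrix of size $m+1$, with $\tau$ of size $m$. Let $G$ be the quotient of $\mathbf C^{m+1}$ by $\mathbf Z^{m+1}$ and the first $m$ columns of $\Omega$. We write $G$ multiplicatively. It is an extension
$$1\longrightarrow\mathbf C^*\longrightarrow G\stackrel{\pi}{\longrightarrow}B\longrightarrow0,\qquad B=\mathbf C^m/(\mathbf Z^m+\tau\mathbf Z^m).$$
The last column of $\Omega$ defines an element $c$ of $G$, and $G/c^{\mathbf Z}$ is the abelian variety with period matrix $\Omega$. Set $b'_0=\pi(c)$. Then $G$ is the complement of the zero section in a line bundle $L\in\operatorname{Pic}^0(B)$, which corresponds to $\pm b'_0$ under the polarization.

The absolute value of $\mathbf C^*$ extends to a continuous homomorphism $\|\cdot\|:G\to\mathbf R_{>0}$ with compact kernel $G^1$. Changing $\sigma$ multiplies $c$ by an element of $\mathbf C^*$, and the positivity of $\operatorname{Im}\Omega$ amounts to $\|c\|<1$.

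Choose $c_0\in G^1$ above $b'_0$, and $c_1,\dots,c_s\in G$. Set $b'_j=\pi(c_j)$. For $0<|t|<1$, we obtain a principally polarized abelian variety with $s$ points:
$$A_t=G/(t^Nc_0)^{\mathbf Z},\qquad b_j(t)=\text{the image of }t^{u_j}c_j .$$
Starting from a very general $\Omega$ and $s$ very general points of $G$, and making the family pass through them, we may and will assume the following:

- the pair $(B,(b'_1,\dots,b'_s,b'_0))$ is generic and $B$ is Hodge generic;
- for one value of $t$, hence for all but countably many, $(A_t,b(t))$ is generic and $A_t$ is Hodge generic.

**(3.2)** We recall how this family extends over a small disk $\Delta$ centered at $0$ ([Mu1]; [Mu2], §1). Locally over $B$, let $\zeta$ be a fiber coordinate on $L$. The charts with coordinates $(\zeta t^{-l},\,t^{l+1}\zeta^{-1})$, for $l\in\mathbf Z$, glue to a manifold $\mathcal G$ over $\Delta$. It contains $G\times\Delta^*$ and has a holomorphic projection $\pi:\mathcal G\to B$. Its central fiber is an infinite chain of $\mathbf P^1$-bundles $P_l$ over $B$. The map $(h,t)\mapsto(t^lh,t)$ extends to an open immersion $G\times\Delta\to\mathcal G$, which identifies $G\times\{0\}$ with the complement $P_l^\circ$ in $P_l$ of the neighboring components.

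Multiplication by $t^Nc_0$ extends to an automorphism $\kappa$ of $\mathcal G$, with
$$\kappa(P_l)=P_{l+N},\qquad\pi\circ\kappa=\pi+b'_0 .$$
The quotient map $\mathcal G\to\mathcal A=\mathcal G/\kappa^{\mathbf Z}$ is an unramified covering, and $\mathcal A$ is projective over $\Delta$. For $N=1$, this is Mumford's rank one degeneration. The general case follows from it by the base change $t\mapsto t^N$ and blow-ups.

We view $\mathcal A$ as a projective scheme over the ring $\mathbf C\{t\}$ of convergent power series. The algebraic closure $K$ of its fraction field is the field of convergent Puiseux series. The geometric generic fiber $A=\mathcal A_K$, with the points $b_j$, is a generic pair of dimension $m+1$ over $K$.

**(3.3)** Let $C$ be a curve over $A$, with finitely many given $K$-points. Apply stable reduction for maps ([FP]) and resolve the singularities of the total space. After a base change $t=t_1^e$, we get a smooth surface $\mathcal C$, proper over the $t_1$-disk, with reduced nodal central fiber, and a morphism $\mathcal C\to\mathcal A$ extending $C\to A$. The given points extend to sections, which meet the central fiber at smooth points.

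Let $\widetilde{\mathcal C}=\mathcal C\times_{\mathcal A}\mathcal G$. Let $\Gamma$ and $\widetilde\Gamma$ be the dual graphs of the central fibers of $\mathcal C$ and $\widetilde{\mathcal C}$, so that $\Gamma=\widetilde\Gamma/\kappa^{\mathbf Z}$. We identify a vertex $E$ with the normalization of the corresponding component.

The map $\widetilde{\mathcal C}\to\mathcal G$ defines a meromorphic section $\zeta$ of the pull-back of $L$, with no zeros or poles outside the central fiber. The *height* of a vertex $E$ of $\widetilde\Gamma$ is
$$\operatorname{ht}(E)=\operatorname{ord}_E(\zeta)/e .$$
One has $\operatorname{ht}(\kappa E)=\operatorname{ht}(E)+N$.

We call $E$, and its image in $\Gamma$, *active* if $\pi$ is not constant on $E$. A *cluster*, in either graph, is a connected component of the subgraph spanned by the vertices that are not active. A cluster of $\widetilde\Gamma$ is mapped by $\pi$ to a single point. We write $\nu(D)$ for the number of edges joining a cluster $D$ to an active vertex.

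**Lemma 3.4.** – *With this notation:*

(i) *The height is harmonic: for each vertex $E$ of $\widetilde\Gamma$, the sum of $\operatorname{ht}(E')-\operatorname{ht}(E)$ over the edges $EE'$ is zero.*

(ii) *Every connected component of $\widetilde\Gamma$ is infinite.*

(iii) *Every cluster $D$ of $\widetilde\Gamma$ maps isomorphically onto a cluster of $\Gamma$, and $\nu(D)\ge1$.*

(iv) *If $E$ runs over the active vertices of $\Gamma$ and $D$ over its clusters, then*
$$-\chi(\mathcal O_C)\ \ge\ \sum_E\bigl(g(E)-1\bigr)+\sum_D\bigl(\nu(D)-1\bigr).$$

**Proof.** The divisor of $\zeta$ has degree $0$ on $E$, because $L\in\operatorname{Pic}^0(B)$. So has the central fiber. Subtracting $\operatorname{ord}_E(\zeta)$ times the second divisor from the first gives (i).

Suppose that $\widetilde\Gamma$ has a finite component. Its stabilizer in $\kappa^{\mathbf Z}$ is trivial, since $\kappa$ shifts heights. The covering $\widetilde{\mathcal C}\to\mathcal C$ is then trivial over a connected component of the central fiber, hence over a neighborhood of it. This gives a non-constant map to $G$ from a smooth compact connected curve $C'$, on which the pull-back of $L$ is trivial. The map $C'\to B$ is not constant, since $\mathbf C^*$ contains no compact curve. As $B$ is simple, the kernel of $\operatorname{Pic}^0(B)\to\operatorname{Pic}^0(C')$ is finite. But $L$ is not torsion. This proves (ii).

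If $\kappa^lD=D$ for a cluster $D$, then $lb'_0=0$, so $l=0$. Thus $D$ maps isomorphically onto a cluster of $\Gamma$. In particular it is finite, and $\nu(D)\ge1$ by (ii).

Finally, $-\chi(\mathcal O_C)$ is the sum of $g(E)-1$ over all vertices of $\Gamma$, plus the number of edges. A cluster with $p$ vertices has at least $p-1$ internal edges, whence (iv). ∎

**Proposition 3.5.** – *Let $m\ge2$. Either $\gamma(m+1)\ge2\gamma(m)$, or there is a family $f:\mathcal C\to B$ of connected curves of weight at most $\gamma(m+1)$ over a generic $B$ of dimension $m$, with irreducible base $T$, whose difference map*
$$\mathcal C\times_T\mathcal C\longrightarrow B,\qquad(z,z')\longmapsto f(z)-f(z')$$
*is dominant.*

**Proof.** Take $s=0$ and $N=1$, and let $C$ be a connected curve of weight $\gamma(m+1)$ over $A$. By lemma 3.4.(iii), the graph $\Gamma$ has an active vertex. Each active vertex is a curve over $B$, hence has weight at least $\gamma(m)$. If there are at least two, lemma 3.4.(iv) gives the first alternative.

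Otherwise, the active vertices of $\widetilde\Gamma$ are the translates $\kappa^lE$ of a single vertex $E$, whose weight is at most $\gamma(m+1)$. The component of $E$ in $\widetilde\Gamma$ is infinite and clusters are finite. Hence $E$ is joined to some $\kappa^lE$ with $l\ne0$, either by an edge or through a cluster. It follows that $\pi(E)$ meets $\pi(E)+lb'_0$.

Thus $lb'_0$ is a difference of two points of $\pi(E)$. It is also a generic point of $B$ over the algebraic closure of the field of moduli of $B$. Spreading out over that field gives the required family. ∎

## 4. Curves through prescribed points

We keep the notation of §3. We first show that, on a free subvariety, one can prescribe the heights of the coordinates at the cost of lowering $w$ by one.

**Lemma 4.1.** – *Let $Z\subset A^r$ be a $w$-free subvariety over $K$, with $w\ge1$. Let $Z^\circ$ be a dense open subset of $Z$, and let $v_1,\dots,v_r$ be integers. There is a $(w-1)$-free subvariety $Z'$ of $B^r$ whose general point is of the form*
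$$\bigl(\pi(h_1(0)),\dots,\pi(h_r(0))\bigr),$$
*where the $h_i$ are $G$-valued holomorphic germs in a root of $t$ such that $(t^{v_1}h_1,\dots,t^{v_r}h_r)$ defines a point of $Z^\circ(K)$.*

**Proof.** After a base change $t=t_1^e$, both $Z$ and $Z^\circ$ are defined over the fraction field of $\mathbf C\{t_1\}$. Let $\mathcal Z$ be the closure of $Z$ in the $r$-th fiber power of $\mathcal A$ over the $t_1$-disk. The central fiber of this fiber power contains
$$P^\circ_{v_1}\times\dots\times P^\circ_{v_r}\simeq G^r$$
as a Zariski open subset. Let $Z_0\subset G^r$ be its intersection with $\mathcal Z$, and let $Y$ be the Zariski closure of the constructible set $\pi(Z_0)$ in $B^r$.

Since $Z^\circ$ is dense in $\mathcal Z$, every point of $Z_0$ is the specialization of a point of $Z^\circ(K)$. In the charts of (3.2), such a point has the form given in the statement. It is therefore enough to prove that $Y$ has a $(w-1)$-free component.

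Write the points of the universal cover of $A_t$ as $x+\Omega_ty$, with $x,y\in\mathbf R^{m+1}$, where $\Omega_t$ is its period matrix. The classes $dy_1,\dots,dy_{m+1}$ span an isotropic subspace of $H^1(A_t,\mathbf C)$. Define $dy'_1,\dots,dy'_m$ on $B$ in the same way. On the covering $G$ of $A_t$, the coordinate $y_{m+1}$ is the single-valued function $\log\|\cdot\|/(N\log|t|)$. For $j\le m$, the forms $dy_j$ and $\pi^*dy'_j$ differ by a constant multiple of $dy_{m+1}$, so they have the same class on $G$.

Suppose that $Y$ has no $(w-1)$-free component; this includes the possibility that $Y$ is empty. By lemma 2.3, the class $[dy'_1,\dots,dy'_{w-1}]$ vanishes on $Y$, hence on an open neighborhood $U$ of $Y$ in $B^r$.

Let $Z_{t_1}\subset A_t^r$ be the fiber of $\mathcal Z$. Let $H:A_t^r\to(\mathbf R/\mathbf Z)^r$ be given by $y_{m+1}$ on each factor, and set $p=(v_1/N,\dots,v_r/N)$. The fiber $H^{-1}(p)$ consists of the images of the points $(t^{v_i}h_i)_i$, with $h\in(G^1)^r$. Since $G^1$ is compact and $\mathcal Z$ is closed, for $t_1$ small enough every such point that lies on $Z_{t_1}$ satisfies $\pi(h)\in U$. Fix such a $t_1\ne0$ for which $A_t$ is Hodge generic and $Z_{t_1}$ has a $w$-free component.

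The inverse image under $H$ of a small ball around $p$ lifts homeomorphically to a neighborhood of $\prod_it^{v_i}G^1$ in $G^r$. Let $O_1$ be its open subset on which $\pi$ takes values in $U$, and let $O_2$ be the complement of $H^{-1}(p)$ in $A_t^r$. These two open sets cover $Z_{t_1}$.

The class $[dy_1,\dots,dy_{w-1}]$ vanishes on $O_1$, by the choice of $U$. The class $[dy_{m+1}]$ is the pull-back by $H$ of a class of top degree on the torus, so it vanishes on $O_2$. Their cup product, which is $\pm[dy_1,\dots,dy_{w-1},dy_{m+1}]$, therefore vanishes on $Z_{t_1}$. This contradicts lemma 2.3. ∎

**Proposition 4.2.** – *Let $m\ge2$ and $w\ge1$. Let $F\subset\{1,\dots,r\}\times\mathbf Z^s$, and assume that $(F,\delta)$ is $w$-realizable in dimension $m+1$. Then:*

(i) *There is a subset $F'$ of $\{1,\dots,r\}\times\mathbf Z^{s+1}$ such that $(F',\delta)$ is $(w-1)$-realizable in dimension $m$ and*
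$$|F'|\ \ge\ 2|F|-\frac{\delta}{\gamma(m)} .$$

(ii) *If $r=1$, then $|F|\le\delta$.*

**Proof.** Choose integers $u_1,\dots,u_s$, $v_1,\dots,v_r$ and $N\ge1$ such that the numbers
$$\operatorname{ht}(\mu)=v_i+\textstyle\sum_j\lambda_ju_j,\qquad\mu=(i,\lambda)\in F,$$
are pairwise distinct modulo $N$. Form the degeneration of §3 with these $N$ and $u_j$.

The pair $(A,b)$ is generic over $K$. Hence there are a $w$-free subvariety $Z$ of $A^r$ and a dense open subset $Z^\circ$ with the following property: for each $a\in Z^\circ(K)$, some curve of weight at most $\delta$ passes through all the points $a_i+b_\lambda$, for $(i,\lambda)\in F$.

Let $Z'$ be given by lemma 4.1. Choose a countable algebraically closed subfield $k_0$ of $\mathbf C$ over which $B$, the $b'_j$ and $Z'$ are defined. Let $a'$ be a very general point of $Z'$. Then $Z'$ is the smallest $k_0$-subvariety containing $a'$, and $a'$ comes from a point $a=(t^{v_i}h_i)_i$ of $Z^\circ(K)$. Apply (3.3) to a curve of weight at most $\delta$ through the points $a_i+b_\lambda$.

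For $\mu=(i,\lambda)\in F$, the corresponding section of $\mathcal C$ lifts to a section of $\widetilde{\mathcal C}$ whose image in $\mathcal G$ is
$$t^{\operatorname{ht}(\mu)}\,h_i\,c_1^{\lambda_1}\cdots c_s^{\lambda_s}.$$
It meets a component $E_\mu$ of the central fiber, of height $\operatorname{ht}(\mu)$, at a point whose image in $B$ is
$$p_\mu=a'_i+b'_\lambda .$$
Say that an active vertex $E$ of $\widetilde\Gamma$ is *attached* to $\mu$ if either $E=E_\mu$, or $E_\mu$ lies in a cluster adjacent to $E$. In both cases, $p_\mu\in\pi(E)$. By lemma 3.4.(iii), at least one active vertex is attached to each $\mu$.

Let $k$ be the number of active vertices of $\Gamma$. Lemma 3.4.(iv) gives $k\le\delta/\gamma(m)$. Call $\mu$ *ordinary* if no active vertex of $\widetilde\Gamma$ has height $\operatorname{ht}(\mu)$. The heights of the active vertices form at most $k$ classes modulo $N$, so all but at most $k$ elements of $F$ are ordinary.

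If $\mu$ is ordinary, $E_\mu$ lies in a cluster $D$. This cluster is finite and the height is harmonic on it. By the maximum principle, there are active vertices $E^-$ and $E^+$ adjacent to $D$ such that
$$\operatorname{ht}(E^-)\le\operatorname{ht}(\mu)\le\operatorname{ht}(E^+).$$
Both inequalities are strict because $\mu$ is ordinary, so $E^-\ne E^+$. Consequently, there are at least $2|F|-k$ pairs $(\mu,E)$ with $E$ attached to $\mu$.

Choose lifts $E_1,\dots,E_k$ to $\widetilde\Gamma$ of the active vertices of $\Gamma$. If $\kappa^lE_\alpha$ is attached to $\mu$, then
$$p_\mu-lb'_0\in\pi(E_\alpha).$$
For each $\alpha$, only finitely many integers $l$ occur. Replacing the $E_\alpha$ by suitable translates under $\kappa^{\mathbf Z}$, we may assume that these $k$ sets of integers are pairwise disjoint. Let $F'$ be the set of the resulting elements $(\mu,-l)$. Distinct attached pairs give distinct elements, so $|F'|\ge2|F|-k$.

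The disjoint union of $E_1,\dots,E_k$ is a curve over $B$, of weight at most $\delta$ by lemma 3.4.(iv). It passes through all the points prescribed by $F'$ for $a'$ and the generic pair $(B,(b'_1,\dots,b'_s,b'_0))$. By (2.4), this proves (i).

Assume now $r=1$. Since $b'_0,\dots,b'_s$ are linearly independent over $\mathbf Z$, the points $p_\mu$ are pairwise distinct modulo $\mathbf Zb'_0$. Distinct ordinary elements of $F$ thus give distinct clusters $D$ of $\Gamma$, each with $\nu(D)\ge2$. Active vertices have genus at least $2$, so lemma 3.4.(iv) yields $\delta\ge k+(|F|-k)$. This proves (ii). ∎

It will be convenient to write the inequality in (i) as
$$2^m|F'|\ \ge\ 2^{m+1}|F|-\delta\,\varphi(m).\tag{4.3}$$

**Corollary 4.4.** – *Assume that $r=1$ and that $(F,\delta)$ is realizable in dimension $m\ge3$. Then*
$$2^m|F|\ \le\ \delta\Bigl(8+\sum_{j=3}^{m-1}\varphi(j)\Bigr).$$

**Proof.** Apply (4.3) repeatedly until the dimension is $3$, and then apply proposition 4.2.(ii). ∎

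## 5. Curves that join two general points

The next proposition supplies free subvarieties in the second case of proposition 3.5.

**Proposition 5.1.** – *Let $B$ be an abelian variety of dimension $m$. Let $f:\mathcal C\to B$ be a family of connected curves over $B$, with irreducible base $T$, whose difference map is dominant. Let $r$ and $w$ be positive integers such that*
$$m\ge2(rw+r+1).$$
*Then the closure in $B^r$ of the set of $r$-tuples of points lying on a translate of a curve of the family is $w$-free.*

**Proof.** Shrink $T$ so that it is smooth, and replace it by $T\times B$ so as to include all translates. Let $V$ be the tangent space to $B$ at the origin. Choose a general point of $T$, with tangent space $S$, and let $C$ be the fiber over it. By generic smoothness, the differential of the difference map is surjective at a general point of $C\times C$.

Let $\ell$ be the line subbundle of $V\otimes\mathcal O_C$ that contains the image of the tangent bundle of $C$. The differential of $f$ induces a morphism of vector bundles
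$$\varepsilon:S\otimes\mathcal O_C\longrightarrow(V\otimes\mathcal O_C)/\ell .$$
For each $z\in C$, choose a splitting of $T_z\mathcal C\to S$, and compose it with $df$ to get a linear map $M_z:S\to V$. It reduces to $\varepsilon_z$ modulo $\ell_z$. Because of the translations, $\operatorname{rank}M_z\ge m-1$. For general $z$ and $z'$, the image of $M_z-M_{z'}$ spans $V$ together with $\ell_z$ and $\ell_{z'}$, so that
$$\operatorname{rank}(M_z-M_{z'})\ge m-2.\tag{5.2}$$

We claim that there are points $z_1,\dots,z_r$ of $C$ such that, for each $j\le r$ and each non-zero $(\alpha_1,\dots,\alpha_j)$,
$$\operatorname{rank}(\alpha_1M_{z_1}+\dots+\alpha_jM_{z_j})\ \ge\ \lfloor m/2\rfloor-1-j.\tag{5.3}$$
Any point will do for $z_1$. Suppose that $z_1,\dots,z_j$ have been found and that no point is suitable as $z_{j+1}$. Set $R=\lfloor m/2\rfloor-3-j$. Let $I\subset C\times\mathbf P^j$ be the set of pairs $(z,[\alpha_0:\dots:\alpha_j])$ for which the map
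$$\alpha_0\,\varepsilon_z+\sum_{i=1}^j\alpha_iM_{z_i}\ :\ S\longrightarrow V/\ell_z$$
has rank at most $R$. This is a closed subset, and by assumption it maps onto $C$. It therefore contains an irreducible complete curve $I_0$ that maps onto $C$.

If $I_0$ meets the hyperplane $\alpha_0=0$, some non-trivial combination of $M_{z_1},\dots,M_{z_j}$ has rank at most $R+1$. This contradicts (5.3).

Otherwise, the image of $I_0$ in $\mathbf P^j$ is complete and lies in an affine space, so it is a point. There is then a fixed map $M:S\to V$ such that $\operatorname{rank}(M_z-M)\le R+1$ for all $z$. Hence
$$\operatorname{rank}(M_z-M_{z'})\le2R+2<m-2$$
for all $z$ and $z'$. This contradicts (5.2), and the claim is proved.

By our assumption on $m$, every non-trivial combination $M_\alpha=\sum_{i=1}^r\alpha_iM_{z_i}$ has rank at least $rw$. We now choose $\xi_1,\dots,\xi_w\in V^*$ successively so that the $rw$ linear forms $\xi_j\circ M_{z_i}$ on $S$ are independent.

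Suppose that $\xi_1,\dots,\xi_l$ have been chosen, with $l<w$, and let $S'$ be the common kernel of the corresponding $rl$ forms. For each $\alpha\ne0$, the space $M_\alpha(S')$ has dimension at least $rw-rl\ge r$. As $[\alpha]$ varies in $\mathbf P^{r-1}$, the annihilators of these spaces sweep out a subset of $V^*$ of dimension at most $(r-1)+(m-r)<m$. For $\xi_{l+1}$ outside this subset, the $r$ forms $\xi_{l+1}\circ M_{z_i}$ are independent on $S'$, as required.

Finally, consider the map to $B^r$ from the $r$-th fiber power of $\mathcal C$ over $T$, which is irreducible. The image of its differential at $(z_1,\dots,z_r)$ contains the image of $(M_{z_1},\dots,M_{z_r}):S\to V^r$. The pull-back of $[\xi_1,\dots,\xi_w]$ is therefore non-zero at that point. ∎

## 6. The lower bound

**Theorem 6.1.** – *Let $X$ be a very general polarized complex abelian variety of dimension $n\ge2$, of any polarization type. Every smooth connected projective curve $C$ with a non-constant morphism to $X$ satisfies*
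$$g(C)\ \ge\ 1+2^n\,(4n)^{-8\sqrt n}.$$
*Equivalently, $X$ is not an isogeny factor of any Jacobian of dimension smaller than this bound.*

**Proof.** The variety $X$ is isogenous to a generic principally polarized abelian variety, so we must show that $\varphi(n)\le(4n)^{8\sqrt n}$. Set
$$\Phi(n)=\max_{2\le j\le n}\varphi(j),$$
and note that $4\le\Phi(n)\le2^n$.

Let $m\ge18$, and let $w\ge1$ be the largest integer such that $2(2w+1)^2\le m$. We claim that
$$\Phi(m+1)\ \le\ \max\bigl\{\Phi(m),\ 4m\,\Phi(m-w)\bigr\}.\tag{6.2}$$
In the first case of proposition 3.5, one has $\varphi(m+1)\le\varphi(m)$, and (6.2) holds.

In the second case, set $\delta=\gamma(m+1)$ and $r=4w$, so that $rw+r+1=(2w+1)^2$. By proposition 5.1, the pair $(\{1,\dots,r\},\delta)$, with $s=0$, is $w$-realizable in dimension $m$. Apply proposition 4.2.(i) $w$ times. We get a subset $F$ of $\{1,\dots,r\}\times\mathbf Z^w$ such that $(F,\delta)$ is $0$-realizable in dimension $m-w$ and, by (4.3),
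$$2^{m-w}|F|\ \ge\ 2^mr-\delta\sum_{j=m-w}^{m-1}\varphi(j)\ \ge\ 2^mr-\delta\,w\,\Phi(m).$$

For some $i$, the set $F_i$ of elements of $F$ with first coordinate $i$ has at least $|F|/r$ elements. Forgetting the other points, we see from (2.4) that $(F_i,\delta)$ is realizable in dimension $m-w\ge3$. Corollary 4.4 gives
$$2^m-\frac\delta4\,\Phi(m)\ \le\ 2^{m-w}|F_i|\ \le\ \delta\Bigl(8+\sum_{j=3}^{m-w-1}\varphi(j)\Bigr)\ \le\ \delta\,m\,\Phi(m-w).$$
Multiplying by $2/\delta$, we obtain
$$\varphi(m+1)\ \le\ \tfrac12\Phi(m)+2m\,\Phi(m-w).$$
The right-hand side is the average of the two terms in (6.2), and the claim follows.

We now prove $\Phi(n)\le(4n)^{8\sqrt n}$ by induction on $n$. For $n\le18$, it follows from $\Phi(n)\le2^n$. For $m\ge18$, the choice of $w$ gives $m+1\le2(2w+3)^2$, whence
$$\sqrt{m+1}-\sqrt{m-w}\ \ge\ \frac{w+1}{2\sqrt{m+1}}\ \ge\ \frac{w+1}{2\sqrt2\,(2w+3)}\ >\ \frac18 .$$
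By the induction hypothesis,
$$4m\,\Phi(m-w)\ \le\ (4m)^{1+8\sqrt{m-w}}\ \le\ (4m+4)^{8\sqrt{m+1}} .$$
Together with (6.2), this completes the induction. ∎

The same estimate holds, up to a factor $n$, for each general point that the curve is required to contain.

**Corollary 6.3.** – *Let $(X,(b_1,\dots,b_p))$ be a very general principally polarized complex abelian variety of dimension $n\ge3$ with $p$ points. Every irreducible curve in $X$ through $b_1,\dots,b_p$ has geometric genus at least*
$$1+\frac pn\,2^n\,(4n)^{-8\sqrt n}.$$

**Proof.** Apply corollary 4.4 to the standard basis $F$ of $\mathbf Z^p$, with $\delta$ the weight of the normalization of the curve. We get $2^np\le\delta\,n\,\Phi(n)$. ∎
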